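\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\one}{\mathbf 1}

\title[Non-attractive and condensing zero-range processes]{Hydrodynamic limit of non-attractive and condensing zero-range processes with long jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the hydrodynamic limit of the symmetric zero-range process on $\bb Z^d$, with long or finite-range jumps, for every Lipschitz interaction rate that has a positive, possibly infinite, limit. No attractiveness, entropy bound or stochastic domination is required. In particular we cover condensing rates and bounded profiles exceeding the critical density, for which the limit is a fractional or classical Stefan problem. The initial state is subject to a condition of capacity type. For bounded rates and profiles not exceeding the critical density, this condition is also necessary for convergence with local equilibrium. It can be dropped when the rate grows like $k^\gamma$ with $\gamma>(1-\alpha/d)_+$, where $\alpha$ is the order of the jumps, and this exponent is sharp for $\alpha<d$.
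\end{abstract}

\maketitle

\section{Introduction}

The passage from a conservative particle system to a partial differential equation is well understood when the system is attractive or has light-tailed invariant measures, and when its initial law satisfies an entropy bound; see \cite{GPV,KL}. These assumptions keep the mass from accumulating on a few sites. The zero-range process is the natural model on which to ask how far they are needed, since for suitable rates it produces such accumulations by itself \cite{Eva,GSS}.

For symmetric long jumps, Jara \cite{Jar} derived the fractional equation $\partial_tu=\mc L\phi(u)$. His theorem concerns non-decreasing rates and initial laws that satisfy an entropy bound and are dominated by an invariant measure. For non-monotone rates with all exponential moments he obtained a statement conditional on a uniqueness conjecture. Later work on long jumps includes asymmetric systems \cite{SS}, stationary states of boundary-driven zero-range processes \cite{BGJS}, and exclusion-type models for the fractional porous medium equation \cite{CPG}. Uniqueness theorems for bounded solutions of the equation were proved in \cite{DEJ,GMP}.

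For finite-range jumps on the torus, the entropy method covers non-monotone rates with all exponential moments \cite[Chapter 5]{KL}, and rates of convergence are known for a class of attractive systems \cite{MMM}. For condensing rates, Stamatakis \cite{Sta} proved the hydrodynamic limit from smooth profiles lying strictly below the critical density. For general profiles, Loulakis and Stamatakis \cite{LS} obtained an equation for generalized Young measures. They left open the derivation of a closed equation for the density.

The aim of this article is to prove a single theorem that covers non-attractive and condensing systems, with either type of jump and any bounded profile, and to determine which initial states it can allow. To our knowledge the supercritical case is new even for nearest-neighbor jumps.

We use the $H_{-1}$ method of Chang and Yau \cite{CY}, which needs no two-blocks estimate. It was applied to zero-range dynamics in \cite{GQ,Jar2}. Two observations extend it to our setting. First, a site with a large number $k$ of particles contributes about $-2k(g(k)-\phi(u))$ to the derivative of the squared norm. This has the right sign up to $o(k)$, so the mass on such sites never has to be shown to be small. Second, the norm need not be applied to all the particles. We mark most of them at time zero, by means of a Green potential, and measure only the marked ones. This replaces the couplings used for attractive systems.

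The article is organized as follows. Section \ref{s2} contains the definitions and the results. In Section \ref{s3} we prove the main theorem, postponing three lemmas. These are the one-block estimate, proved in Section \ref{s4} with no assumption on the initial entropy; a commutator estimate needed in infinite volume, proved in Section \ref{s5}; and the choice of the marked particles, made in Section \ref{s6}. Section \ref{s7} treats the hydrodynamic equation. In Section \ref{s8} we remove the capacity condition for rates that grow fast enough. Appendices \ref{A} and \ref{B} contain the converse statements.

\section{The model}
\label{s2}

Let $g:\bb N_0\to[0,\infty)$ satisfy $g(0)=0$, $g(k)>0$ for $k>0$, and
\begin{itemize}
\item[{\bf (LG)}] $|g(k+1)-g(k)|\le\kappa$ for all $k$.
\end{itemize}
The zero-range process with interaction rate $g$ and transition rate $p$ is generated by
\[
L^{zr}f(\xi)=\sum_{x,y\in\bb Z^d}p(y-x)g(\xi(x))\big[f(\xi-\delta_x+\delta_y)-f(\xi)\big].
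\]

\subsection{Transition rates}
We take $p(0)=0$ and assume:
\begin{itemize}
\item[{\bf (P)}] Either $\alpha\in(0,2)$ and $p(z)=h(z)$, where $h$ is even, continuous and positive on $\bb R^d\setminus\{0\}$ and homogeneous of degree $-(d+\alpha)$; or $\alpha=2$ and $p$ is symmetric, with a finite support that generates $\bb Z^d$.
\end{itemize}
In the two cases we set, respectively,
\[
\mc LF(x)=\frac12\int h(y)\big(F(x+y)+F(x-y)-2F(x)\big)dy,
\qquad
\mc LF=\frac12\sum_zp(z)(z\cdot\nabla)^2F .
\]
Let $|\cdot|$ be the Euclidean norm, $B_R=\{|x|\le R\}$, and
\[
w(x)=(1+|x|^2)^{-(d+\alpha)/2},\qquad \theta=\sqrt w .
\]
We have $\sum_zp(z)w(x+z)\le Cw(x)$ by Lemma \ref{elem} below. The construction of Liggett and Andjel \cite{Lig,And} therefore gives a Markov process $\xi_t$ on $\{\xi:\sum_zw(z)\xi(z)<\infty\}$. The expectation of $\sum_zw(z)\xi_t(z)$ is locally bounded in $t$. Dynkin's formula holds for bounded local functions and for linear functions with coefficients $O(w)$.

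\subsection{Invariant measures}
Put $g(k)!=g(1)\cdots g(k)$, and let $\phi_c$ be the radius of convergence of $Z(\varphi)=\sum_k\varphi^k/g(k)!$. Conditions {\bf (LG)}, {\bf (P)} and $\phi_c>0$ are in force throughout the article.

For $\varphi<\phi_c$, the product measure with marginals $\varphi^k/(Z(\varphi)g(k)!)$ is invariant. Its density increases strictly with $\varphi$, from $0$ to a limit $\rho_c\in(0,\infty]$. We write $\phi(\rho)$ for the inverse function and $\nu_\rho$ for the measure of density $\rho$. If $\rho_c<\infty$, then $\phi_c$ and $Z(\phi_c)$ are finite, and $\nu_{\rho_c}$ is defined as well. In this case we set
\[
\phi(\rho)=\phi_c\qquad\text{for }\rho\ge\rho_c .
\]
For finite $\rho\le\rho_c$, a shift of the summation index gives
\begin{equation}\label{ident}
\nu_\rho[g(\xi(0))]=\phi(\rho),\qquad \nu_\rho\big[g(\xi(0))(\xi(0)-1)\big]=\rho\,\phi(\rho).
\end{equation}
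The marginals increase stochastically with $\rho$. Coupling them and using {\bf (LG)}, we see that the non-decreasing function $\phi$ is $\kappa$-Lipschitz. Hence
\begin{equation}\label{lip}
(\phi(a)-\phi(b))^2\le\kappa(a-b)(\phi(a)-\phi(b)),\qquad a,b\ge0 .
\end{equation}

\subsection{Hydrodynamic limit for $\xi_t$}
Let $u_0:\bb R^d\to[0,\infty)$ be measurable, with $M:=\sup u_0<\infty$. A \emph{weak solution} of
\begin{equation}\label{pde}
\partial_tu=\mc L\phi(u),\qquad u(0,\cdot)=u_0,
\end{equation}
is a bounded measurable function $u\ge0$ such that, for all $t\ge0$ and $F\in\mc C_c^\infty(\bb R^d)$,
\[
\int Fu_t\,dx=\int Fu_0\,dx+\int_0^t\!\!\int\phi(u_s)\,\mc LF\,dx\,ds .
\]

\begin{proposition}\label{wp}
Problem \eqref{pde} has a unique weak solution $u$, and $u\le M$.
\end{proposition}

We regard configurations as functions on $\bb Z_n=n^{-1}\bb Z^d$ and set $\xi^n_t(x)=\xi_{tn^\alpha}(nx)$. We write $\tau_x\xi$ for the element $z\mapsto\xi(x+z/n)$ of $\bb N_0^{\bb Z^d}$. For functions on $\bb Z_n$ let $\<f,f'\>=n^{-d}\sum_xf(x)f'(x)$, with corresponding norms $\|\cdot\|_a$, and let
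\[
\mc L_nf(x)=n^\alpha\sum_zp(z)\big(f(x+z/n)-f(x)\big),\qquad \mc E_n(f,f')=-\<f,\mc L_nf'\>.
\]
A sequence of initial laws $\nu^n$ is \emph{associated} to $u_0$ if $\<F,\xi\>\to\int Fu_0$ in $\nu^n$-probability for all $F\in\mc C_c(\bb R^d)$. We say that \emph{the hydrodynamic limit holds} if, for all $T>0$, $F\in\mc C_c(\bb R^d)$ and bounded local $f$,
\begin{gather}
\sup_{t\le T}\Big|\<F,\xi^n_t\>-\int Fu_t\,dx\Big|\longrightarrow0,\label{HL}\\
\int_0^T\frac1{n^d}\sum_{x\in\bb Z_n}F(x)f(\tau_x\xi^n_t)\,dt\longrightarrow\int_0^T\!\!\int F(x)\,\nu_{u_t(x)\wedge\rho_c}[f]\,dx\,dt\label{LE}
\end{gather}
in probability. Thus local equilibrium is part of the assertion.

Define
\[
\omega_n(\xi,\delta)=\sup\big\{\<wf,\xi\>:\ 0\le f\le1,\ \mc E_n(f,f)\le1,\ \|f\|_1\le\delta\big\}.
\]
Our hypotheses are the following.
\begin{itemize}
\item[{\bf (G)}] $\liminf_{k\to\infty}g(k)\ge\phi(M)$.
\item[{\bf (T)}] $\lim_{R\to\infty}\limsup_n\nu^n(\<w\one_{B_R^c},\xi\>>\epsilon)=0$ for all $\epsilon>0$.
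\item[{\bf (D)}] $\lim_{\delta\to0}\limsup_n\nu^n(\omega_n(\xi,\delta)>\epsilon)=0$ for all $\epsilon>0$.
\end{itemize}
Condition {\bf (T)} prevents mass from arriving from infinity. Condition {\bf (D)} says that sets of vanishing volume and bounded capacity carry no mass. We also recall three conditions from \cite{Jar}.
\begin{itemize}
\item[{\bf (FEM)}] $\phi_c=\infty$, that is, the $\nu_\rho$ have all exponential moments.
\item[{\bf (H)}] The relative entropy satisfies $H(\nu^n|\nu_\rho)\le K_0n^d$ for some $\rho\in(0,\rho_c)$ and $K_0<\infty$.
\item[{\bf (C)}] All the $\nu^n$ are stochastically dominated by some $\nu_{\rho'}$.
\end{itemize}

\begin{theorem}\label{t1}
Let $\nu^n$ be associated to $u_0$. The hydrodynamic limit holds in each of the following cases:
\begin{itemize}
\item[i)] {\bf (G)}, {\bf (T)} and {\bf (D)} are satisfied;
\item[ii)] {\bf (FEM)} and {\bf (H)} are satisfied.
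\end{itemize}
\end{theorem}

For bounded rates, {\bf (D)} cannot be weakened.

\begin{theorem}\label{t2}
Let $g$ be bounded and $M\le\rho_c$. Let $\nu^n$ be associated to $u_0$ and satisfy {\bf (T)}. If the hydrodynamic limit holds, then so does {\bf (D)}.
\end{theorem}

For unbounded rates, the need for {\bf (D)} depends on the growth of $g$.

\begin{theorem}\label{t3}
\mbox{}
\begin{itemize}
\item[i)] Suppose that $g(k)\ge ck^\gamma$, with $c>0$ and $\gamma>(1-\alpha/d)_+$. Then the hydrodynamic limit holds for every sequence $\nu^n$ that is associated to $u_0$ and satisfies {\bf (T)}.
\item[ii)] Suppose that $\alpha<d$ and $g(k)\le Ck^{1-\alpha/d}$, and let $u_0$ have compact support. Then there are deterministic configurations, supported in a fixed ball and associated to $u_0$, for which \eqref{HL} holds with $u_0$ in place of $u_t$. For these, the hydrodynamic limit fails unless $u_0=0$ a.e.
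\end{itemize}
\end{theorem}

\subsection{Discussion of the hypotheses}
If $g(k)$ has a limit in $(0,\infty]$, that limit is $\phi_c$, so {\bf (G)} holds for every $M$. This includes all non-decreasing rates. Next, for every $A>0$,
\begin{equation}\label{UI}
\omega_n(\xi,\delta)\le A\delta+\<w,\xi\one\{\xi>A\}\>.
\end{equation}
Hence {\bf (T)} and {\bf (D)} hold whenever the initial occupation variables are uniformly integrable, in particular under {\bf (C)}. If $\alpha>d$, then {\bf (D)} follows from association and {\bf (T)}. Indeed, by Fourier inversion and Lemma \ref{elem}, the functions defining $\omega_n$ satisfy $\|f\|_\infty^2\le C\int(\delta^{-1}+|k|^\alpha)^{-1}dk$, which tends to $0$ with $\delta$.

Theorem 2.5 of \cite{Jar} assumes that $g$ is non-decreasing, that $u_0$ is bounded and differs from a constant by an $L^2$ function, and that {\bf (H)} holds. Its statement asks for {\bf (C)} only under {\bf (FEM)}. Its proof uses {\bf (C)} for bounded rates too, and Remark \ref{rem} shows that this use cannot simply be dropped. With {\bf (C)} in force, that theorem is a special case of Theorem \ref{t1}\,i). Part ii) makes the conditional result \cite[Theorem 7.2]{Jar} unconditional for bounded profiles.

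For a condensing example take $g(k)=1+b/k$ for $k\ge1$, with $b>2$, so that $\rho_c=1/(b-2)$ \cite{GSS}. Theorem \ref{t1} applies to any bounded $u_0$, for instance with independent Poisson occupation variables. The excess $(u-\rho_c)_+$ appears in \eqref{HL} but not in \eqref{LE}, because it sits on a vanishing fraction of the sites. We do not treat unbounded or measure-valued profiles.

\section{Proof of the hydrodynamic limit}
\label{s3}

In this section we prove Theorem \ref{t1}. We usually omit the index $n$. Constants $c,C$ do not depend on $n$.

\subsection{Some elementary estimates}
Let $q(x,y)=n^\alpha p(n(y-x))$ and
\[
\Gamma(f,f')(x)=\sum_yq(x,y)(f(y)-f(x))(f'(y)-f'(x)).
\]
Then $\mc L_n(ff')=f\mc L_nf'+f'\mc L_nf+\Gamma(f,f')$ and $\<1,\Gamma(f,f)\>=2\mc E_n(f,f)$. The formula for $\mc L_n$ also makes sense for functions on $\bb R^d$. Put $\hat f(k)=n^{-d}\sum_xf(x)e^{ik\cdot x}$, and let $\sigma_n(k)=n^\alpha\sum_zp(z)(1-\cos(k\cdot z/n))$ be the symbol of $-\mc L_n$.

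\begin{lemma}\label{elem}
\mbox{}
\begin{itemize}
\item[i)] Let $\varpi$ be $w$ or $\theta$. If $F$ and its derivatives of order at most two are bounded by $\varpi$, then
\[
n^\alpha\sum_zp(z)\big|F(x+z/n)+F(x-z/n)-2F(x)\big|\le C\varpi(x).
\]
In particular $|\mc L_nw|\le Cw$, $|\mc L_n\theta|\le C\theta$ and $\Gamma(\theta,\theta)\le Cw$.
\item[ii)] For $F\in\mc C_c^\infty(\bb R^d)$, $\mc L_nF\to\mc LF$ uniformly, and $|\mc L_nF|\le C(F)w$.
\item[iii)] $\sigma_n(k)\ge c|k|^\alpha$ on $[-\pi n,\pi n]^d$.
\end{itemize}
\end{lemma}

\begin{proof}
For $|z|\le n$ use Taylor's formula and $\sum_{|z|\le n}p(z)|z|^2\le Cn^{2-\alpha}$. For $|z|>n$ we have $n^\alpha p(z)\le Cn^{-d}w(z/n)$. One of $z/n$ and $x+z/n$ has norm at least $|x|/2$, so
\begin{equation}\label{far}
n^\alpha\sum_{|z|>n}p(z)w(x+z/n)\le Cw(x).
\end{equation}
The same bound for $\theta$ follows by Cauchy--Schwarz. Since $\Gamma(\theta,\theta)=\mc L_nw-2\theta\mc L_n\theta$, this proves i).

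For $\alpha=2$, ii) is Taylor's formula. For $\alpha<2$, the jumps with $|z|\le\epsilon n$ contribute $O(\epsilon^{2-\alpha})$ and the others form a Riemann sum.

By scaling, it suffices to prove iii) for $n=1$. In $[-\pi,\pi]^d$, $\sigma_1$ vanishes only at $0$. Near $0$ we have $\sigma_1(k)\ge c\sum_{|z|\le1/|k|}p(z)(k\cdot z)^2\ge c|k|^\alpha$.
\end{proof}

Let $P_r(x-y)$ and $G(x-y)$ be the matrix entries of $P_r=e^{r\mc L_n}$ and $G=(1-\mc L_n)^{-1}$. By iii),
\begin{equation}\label{heat}
P_r(x)\le P_r(0)\le Cn^{-d}r^{-d/\alpha},\qquad 0\le G(x)\le G(0)\xrightarrow[n\to\infty]{}0 .
\end{equation}

Now start the process from a deterministic configuration. For $|F|\le Cw$,
\begin{equation}\label{mart}
\<F,\xi_t\>=\<F,\xi_0\>+\int_0^t\<\mc L_nF,g(\xi_s)\>ds+\mc M_t ,
\end{equation}
where $\mc M$ is a martingale with quadratic variation $n^{-d}\int_0^t\<\Gamma(F,F),g(\xi_s)\>ds$.

We shall \emph{mark} finitely many particles at time zero. At each jump, the particle that moves is chosen uniformly among those at the departure site. Let $\eta_t$ count the marked particles and let $\zeta_t=\xi_t-\eta_t$. A marked particle jumps from $x$ to $y$ at rate $q(x,y)b(\xi(x))$, where $b(k)=g(k)/k\le\kappa$ and $b(0)=0$. Set
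\[
j=b(\xi)\eta,\qquad\text{so that}\qquad j\le\kappa\eta,\quad 0\le g(\xi)-j\le\kappa\zeta .
\]
The drift of $\<w,\zeta_t\>$ is $\<\mc L_nw,b(\xi_t)\zeta_t\>\le C\<w,\zeta_t\>$. Therefore
\begin{equation}\label{mass}
e^{-Ct}\<w,\zeta_t\>\ \text{ and }\ e^{-Ct}\<w,\xi_t\>\ \text{ are supermartingales.}
\end{equation}

Suppose that the initial configurations are associated to $u_0$ and satisfy {\bf (T)}. Then $\<w,\xi_0\>$ is bounded, and $\sup_{t\le T}\<w,\xi_t\>$ is tight. By \eqref{mart}, for $F\in\mc C_c^\infty(\bb R^d)$ and $\epsilon>0$,
\begin{equation}\label{equi}
\lim_{\delta\to0}\limsup_n\bb P\Big(\sup_{s,t\le T,\ |t-s|\le\delta}|\<F,\xi_t-\xi_s\>|>\epsilon\Big)=0 .
\end{equation}
Marking the particles initially in $B_{R'}$ gives
\[
\bb E\<w\one_{B_R^c},\xi_t\>\le\<\one_{B_{R'}},\xi_0\>\sup_{B_R^c}w+e^{Ct}\<w\one_{B_{R'}^c},\xi_0\>,
\]
and consequently
\begin{equation}\label{tail}
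\lim_{R\to\infty}\limsup_n\sup_{t\le T}\bb E\<w\one_{B_R^c},\xi_t\>=0 .
\end{equation}

\subsection{Deterministic initial configurations}
\label{s3.2}
Consider an array $\mc Y_{n,A}(\xi)\ge0$, non-increasing in $A\in\bb N$. Call it \emph{negligible} if $\lim_A\limsup_n\nu^n(\mc Y_{n,A}>\epsilon)=0$ for all $\epsilon>0$. Association, {\bf (T)} and {\bf (D)} amount to the negligibility of countably many arrays. Put
\[
\chi(k)=k\,(\phi(M)-g(k))_+ .
\]
We claim that in both cases of Theorem \ref{t1} we have {\bf (T)}, {\bf (D)} and
\begin{itemize}
\item[{\bf (U)}] For each $T\in\bb N$, the array $\int_0^T\bb E_\xi\<w,\chi(\xi_t)\one\{\xi_t>A\}\>dt$ is negligible.
\end{itemize}
In case i), $\chi(k)=o(k)$, so {\bf (U)} follows from \eqref{mass}. In case ii), the entropy with respect to $\nu_\rho$ does not increase in time. The entropy inequality and Jensen's inequality give, for $0\le f\le1$, $J\ge0$ and $a>0$,
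\[
\bb E_{\nu^n}\<f,J(\xi_t)\>\le a^{-1}\big(K_0+\|f\|_1\log\nu_\rho[e^{aJ(\xi(0))}]\big).
\]
Take $f=w$ and $J(k)=k\one\{k>A\}$, and let $A\to\infty$ and then $a\to\infty$. This gives {\bf (U)} and, by \eqref{UI}, {\bf (D)}. The choice $J(k)=k$, $f=w\one_{B_R^c}/\sup_{B_R^c}w$ gives {\bf (T)}.

Countably many negligible arrays form, for each $n$, a random element of the compact space $[0,\infty]^{\bb N}$. Every subsequence has a further subsequence along which these elements converge in law. By Skorohod's representation theorem, we can couple the initial configurations along it so that, almost surely, $\lim_A\lim_n\mc Y_{n,A}=0$ for each array. By bounded convergence, it suffices to prove \eqref{HL} and \eqref{LE} for deterministic configurations, possibly indexed by a subsequence, that are associated to $u_0$ and satisfy {\bf (T)}, {\bf (D)} and {\bf (U)}. We fix such configurations, and a time $T$.

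\subsection{The $H_{-1}$ norm}
\label{s3.3}
For a bounded function $e$ on $\bb Z_n$ define
\[
U=G(\theta e),\qquad Q(e)=\<\theta e,U\>=\|U\|_2^2+\mc E_n(U,U),\qquad Y=\mc L_n(\theta U)+we .
\]
For bounded $f$, and for $F\in\mc C_c^\infty(\bb R^d)$,
\begin{gather}
\<\theta U,\mc L_nf\>=-\<w,ef\>+\<Y,f\>,\label{parts}\\
\<F,e\>^2\le\<F/\theta,(1-\mc L_n)(F/\theta)\>\,Q(e)\le C(F)Q(e).\label{dual}
\end{gather}
The next lemma says that the error $Y$ is controlled by $Q$ and varies slowly.

\begin{lemma}[Commutator lemma]\label{comm}
There are $C<\infty$ and $c_n\to0$ such that, for all bounded $e$,
\[
\|Y/\theta\|_2^2\le CQ(e),\qquad n^{-\alpha}\|\mc L_nY\|_1\le c_n\big(Q(e)^{1/2}+\<w,|e|\>\big).
\]
\end{lemma}

Let $\iota_\epsilon$ be a standard mollifier. Set $v_t=\iota_{\epsilon_n}*u_t$ and $\psi_t=\iota_{\epsilon_n}*\phi(u_t)$, so that $0\le v\le M$ and $0\le\psi\le\phi(M)$. The weak formulation gives
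\[
\partial_tv=\mc L_n\psi+r,\qquad r=\phi(u)*(\mc L-\mc L_n)\iota_{\epsilon_n}.
\]
By Lemma \ref{elem}, we can let $\epsilon_n\to0$ so slowly that $\sup|r|\to0$ and $n\epsilon_n\to\infty$. The oscillation of $v_t$ and $\psi_t$ on lattice cells then tends to zero uniformly. By Lebesgue's differentiation theorem, for every $t$ and $F\in\mc C_c(\bb R^d)$,
\begin{equation}\label{moll}
\<w,|\psi_t-\phi(v_t)|\>\to0,\qquad \<F,v_t\>\to\int Fu_t\,dx .
\end{equation}

\begin{lemma}[Marking lemma]\label{mark}
There are finite configurations $\eta_0\le\xi_0$ such that $\<w,\xi_0-\eta_0\>\to0$ and $Q(\eta_0-v_0)\to0$.
\end{lemma}

Mark the particles of $\eta_0$. By \eqref{mass},
\begin{equation}\label{small}
\sup_{t\le T}\bb E\<w,\zeta_t\>\to0,\qquad \sup_{t\le T}\bb E\<w,\xi_t\>\le C .
\end{equation}
Put $e_t=\eta_t-v_t$ and $Q_t=Q(e_t)$. For fixed $n$, $Q_t$ is a bounded function of time and of finitely many positions, and it is Lipschitz in time. Dynkin's formula gives
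\[
\frac d{dt}\bb EQ_t=\bb E\big[2\<\theta U,\mc L_n(j-\psi)-r\>+\<\mc N,j\>\big],
\]
where
\begin{align*}
\mc N(x)&=\sum_yq(x,y)\big[(w(x)+w(y))G(0)-2\theta(x)\theta(y)G(y-x)\big]\\
&=G(0)\Gamma(\theta,\theta)(x)+2\theta(x)\sum_yq(x,y)\theta(y)\big(G(0)-G(y-x)\big).
\end{align*}
We have $\sum_yq(x,y)(G(0)-G(y-x))=1-G(0)$. By symmetry and Lemma \ref{elem}\,i), replacing $\theta(y)$ by $\theta(x)$ changes the last sum by at most $CG(0)\theta(x)$. Thus $\mc N\le(2+CG(0))w$. From \eqref{heat} and \eqref{parts} we obtain
\begin{equation}\label{main}
\frac d{dt}\bb EQ_t\le\bb E\big[-2\<w,D\>+2\<Y,j-\psi\>+Q_t\big]+o(1),
\end{equation}
uniformly in $t\le T$, where
\[
D=(\eta-v)(j-\psi)-j .
\]

Since $j\le\kappa\eta$, we have $D\ge j\eta-C\eta$. By Lemma \ref{comm},
\[
2\<Y,j-\psi\>\le CQ_t+\kappa^{-1}\<w,j^2+\psi^2\>\le CQ_t+\<w,j\eta\>+C .
\]
Gronwall's lemma now gives the a priori bound
\begin{equation}\label{apriori}
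\sup_{t\le T}\bb EQ_t+\int_0^T\bb E\<w,j_t\eta_t\>dt\le C .
\end{equation}

Let $\bb M_n$ be the product of Lebesgue measure on $[0,T]$, of $\bb P$, and of $n^{-d}\sum_xw(x)\delta_x$. Let $m_n$ be its image under $(t,v_t(x),\tau_x\xi_t)$. This is a finite measure on $[0,T]\times[0,M]\times\bb N_0^{\bb Z^d}$, whose coordinates we call $(t,v,\xi)$.

\begin{lemma}[One-block estimate]\label{block}
The sequence $m_n$ is tight. Every limit point $m$ satisfies $\int\xi(0)\big(1+g(\xi(0))\big)dm<\infty$. Moreover, there is a finite measurable function $\rho=\rho(\xi)\le\rho_c$ such that, under $m$, the conditional law of $\xi$ given $(t,v,\rho)$ is $\nu_\rho$.
\end{lemma}

We assume the three lemmas for now and complete the proof.

\subsection{Identification of the limit}
It suffices to work along a subsequence for which $m_n\to m$. Fix $K\ge\phi(M)$ and $\ell>0$. Put $g_K=g\wedge K$ and $S=P_{\ell n^{-\alpha}}$. Then $Sf(x)=\sum_zs_\ell(z)f(x+z/n)$, where the probability $s_\ell$ does not depend on $n$, and $\max s_\ell\le C\ell^{-d/\alpha}$. Write
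\[
j-\psi=\big(j-g_K(\xi)\big)+\big(Sg_K(\xi)-\psi\big)+(1-S)g_K(\xi).
\]
For the last term, $|\<Y,(1-S)g_K(\xi)\>|\le K\ell n^{-\alpha}\|\mc L_nY\|_1$. Its expectation tends to zero by Lemma \ref{comm}, \eqref{small} and \eqref{apriori}. To the other two terms we apply Young's inequality. With
\[
D_K=2D-\kappa^{-1}\big(j-g_K(\xi)\big)^2 ,
\]
inequality \eqref{main} and $Q_0\to0$ give
\begin{multline}\label{main2}
\bb EQ_t+\int_0^t\bb E\<w,D_K\>ds\\
\le C\int_0^t\bb EQ_s\,ds+\frac1\kappa\int_0^t\bb E\big\<w,(Sg_K(\xi)-\psi)^2\big\>ds+o(1).
\end{multline}
Here $C$ does not depend on $K$ or $\ell$.

Highly occupied sites are handled by the pointwise bound
\begin{equation}\label{sign}
D_K\ge-2\chi(\xi)-2K\zeta-C(K).
\end{equation}
To prove it, let $j'=(j-K)_+$, so that $j'\le\kappa\eta$. We have $D\ge j(\eta-1-M)-\phi(M)\eta$. Since $j\le g(\xi)$, we also have $(j-g_K(\xi))^2\le\kappa\eta j'+K^2$. Hence
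\[
D_K\ge2\big(j\wedge K-\phi(M)\big)\eta+j'(\eta-2-2M)-2K(1+M)-K^2/\kappa .
\]
The second term is at least $-\kappa(2+2M)^2$. On occupied sites,
\[
(j\wedge K)\eta\ge g_K(\xi)\eta^2/\xi\ge g_K(\xi)(\eta-\zeta).
\]
Finally $(g_K(\xi)-\phi(M))\eta\ge-\chi(\xi)$, because $K\ge\phi(M)$. This proves \eqref{sign}.

By \eqref{sign}, \eqref{small} and {\bf (U)},
\[
\lim_{A\to\infty}\limsup_n\int(-D_K-A)_+\,d\bb M_n=0 ,
\]
so Fatou's lemma applies to $D_K$. The $\bb M_n$-measure of $\{\eta\ne\xi\}$ tends to zero by \eqref{small}, and $\psi-\phi(v)\to0$ in $\bb M_n$-measure by \eqref{moll}. Let $m^t$ be the restriction of $m$ to times in $[0,t]$; the time marginal of $m$ has no atoms. Writing $g$ for $g(\xi(0))$, we obtain
\begin{align*}
\liminf_n\int_0^t\bb E\<w,D_K\>ds
&\ge2\int\big[(\xi(0)-v)(g-\phi(v))-g\big]dm^t-\frac1\kappa\int(g-K)_+^2dm\\
&=2\int(\rho-v)(\phi(\rho)-\phi(v))\,dm^t-\frac1\kappa\int(g-K)_+^2dm .
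\end{align*}
The equality follows from Lemma \ref{block} and \eqref{ident}. The last integral vanishes as $K\to\infty$, since $g^2\le\kappa\xi(0)g$ is integrable.

The function $\sum_zs_\ell(z)g_K(\xi(z))$ is bounded and continuous. Its variance under $\nu_\rho$ is at most $K^2\max s_\ell$. Therefore, as $n\to\infty$, then $\ell\to\infty$ and then $K\to\infty$, the second term on the right of \eqref{main2} tends to $\kappa^{-1}\int(\phi(\rho)-\phi(v))^2dm^t$. Let $\bar Q(t)=\limsup_n\bb EQ_t$, which is bounded by \eqref{apriori}. Using \eqref{lip}, we arrive at
\[
\bar Q(t)+\int(\rho-v)(\phi(\rho)-\phi(v))\,dm^t\le C\int_0^t\bar Q(s)\,ds .
\]
It follows that $\bar Q\equiv0$ and that $\phi(\rho)=\phi(v)$ $m$-a.e. The latter means $\rho=v\wedge\rho_c$.

It is enough to prove \eqref{HL} and \eqref{LE} for smooth $F$. By \eqref{dual}, \eqref{moll} and \eqref{small}, $\<F,\xi_t\>\to\int Fu_t$ in probability for each $t$. Together with \eqref{equi}, this gives \eqref{HL}.

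For \eqref{LE}, let $f_t(x)=f(\tau_x\xi_t)$ and $\bar f(v)=\nu_{v\wedge\rho_c}[f]$; the function $\bar f$ is continuous. We have $|\<F,(1-S)f_t\>|\le C(F,f)\ell n^{-\alpha}$. Since $\rho=v\wedge\rho_c$, the same variance bound gives
\[
\limsup_n\int_0^T\bb E\<w,|Sf_t-\bar f(v_t)|\>dt\le C(f)(\max s_\ell)^{1/2}.
\]
Also $\<F,\bar f(v_t)\>\to\int F\bar f(u_t)$. Letting $\ell\to\infty$ proves \eqref{LE}, and with it Theorem \ref{t1}. \qed

\section{The one-block estimate}
\label{s4}

In this section we prove Lemma \ref{block}. We have no bound on the initial entropy, so we first pass to the limit and then classify the stationary measures. The classification adapts the free energy argument of Holley \cite{Hol}.

\begin{lemma}\label{class}
Let $\mu$ be a translation-invariant probability on $\bb N_0^{\bb Z^d}$ with $\mu[\xi(0)+g(\xi(0))^2]<\infty$. Suppose that $\mu[L^{zr}f]=0$ for all bounded local $f$. Then $\mu$ is a mixture of the measures $\nu_\rho$ with finite $\rho\le\rho_c$.
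\end{lemma}

\begin{proof}
We may assume that $\bar g=\mu[g(\xi(0))]>0$. Define measures $\mu_x$ of mass $\bar g$ by $\mu_x[f]=\mu[g(\xi(x))f(\xi-\delta_x)]$. Fix a cube $\Lambda$. For $a\in\bb N_0^\Lambda$ write $\mu(a)$ and $\mu_x(a)$ for the marginals, and put $\pi(a)=\mu(a)\prod_{x\in\Lambda}g(a(x))!$. The configuration in $\Lambda$ has three kinds of transitions $a'\to a''$, with the following mean fluxes $J$:
\[
\begin{array}{lll}
\text{transition}&\text{flux }J&\pi(a'')/\pi(a')\\[3pt]
a+\delta_x\to a+\delta_y\quad&p(y-x)\mu_x(a)&\mu_y(a)/\mu_x(a)\\[2pt]
a+\delta_x\to a&\sum_{y\notin\Lambda}p(y-x)\mu_x(a)&\mu(a)/\mu_x(a)\\[2pt]
a\to a+\delta_x&\sum_{y\notin\Lambda}p(y-x)\mu[g(\xi(y));\xi|_\Lambda=a]\quad&\mu_x(a)/\mu(a).
\end{array}
\]
Consider the sum of $J\log(\pi(a'')/\pi(a'))$ over all transitions with $J>0$. By $\log_+s\le\sqrt s$ and Cauchy--Schwarz, the sum of its positive terms is finite. Moreover, the positive terms from the last two lines add up to at most
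\[
\bar g^{1/2}\big(1+\mu[g(\xi(0))^2]^{1/2}\big)\sum_{x\in\Lambda,\ y\notin\Lambda}p(y-x)=o(|\Lambda|).
\]
Apply $\mu[L^{zr}f]=0$ to the truncation of $\log\pi$ at $\pm N$, and let $N\to\infty$. By monotone convergence, the positive and the negative terms have the same total. The full sum is thus zero, and
\[
\sum_{x,y\in\Lambda}p(y-x)\sum_a\mu_x(a)\log\frac{\mu_x(a)}{\mu_y(a)}\le o(|\Lambda|).
\]
Fix $z$ with $p(z)>0$ and a local $f$ with $|f|\le1$. By Pinsker's inequality and translation invariance, the left side is at least
\[
(1-o(1))\,|\Lambda|\,p(z)\big(\mu_0[f]-\mu_z[f]\big)^2/(2\bar g).
\]
Hence $\mu_0=\mu_z$. The support of $p$ generates $\bb Z^d$, so all the $\mu_x$ coincide.

It follows that $\pi(a)$ depends only on $\sum_xa(x)$, so $\mu$ is exchangeable. By de Finetti's theorem, the $\xi(x)$ are i.i.d.\ given their empirical law $\mathsf q$. This law is not changed by removing a particle. Testing $\mu_0=\mu_z$ against functions of $(\xi(0),\xi(z),\mathsf q)$ gives, almost surely,
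\[
g(k+1)\mathsf q(k+1)\mathsf q(l)=g(l+1)\mathsf q(l+1)\mathsf q(k),\qquad k,l\ge0 .
\]
If $\mathsf q(0)=0$, the choice $l=k+1=\min\operatorname{supp}\mathsf q$ gives a contradiction. So we may take $l=0$ and obtain $\mathsf q(k)=\mathsf q(0)\varphi^k/g(k)!$ for some $\varphi\ge0$. Since $\mathsf q$ has finite mean, it is the marginal of some $\nu_\rho$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{block}]
For fixed $z$, both $w(x+z/n)/w(x)\to1$ and $v_t(x+z/n)-v_t(x)\to0$ uniformly. By \eqref{small}, $\int\xi(z)dm_n$ is bounded. Hence $m_n$ is tight, and every limit point $m$ is invariant under shifts of $\xi$ with $(t,v)$ held fixed. Since $\bb M_n(\eta\ne\xi)\to0$, the moment bound follows from \eqref{small}, \eqref{apriori} and Fatou's lemma.

Let $f$ be bounded and local. Dynkin's formula gives $|\int L^{zr}f\,dm_n|\le C(f)n^{-\alpha}$. By \eqref{far} and \eqref{small}, for large $N$ the jumps starting outside $B_N$ contribute at most $C(f)(N^{-\alpha}+n^{-\alpha})$ to this integral. Under $m$ they contribute at most $C(f)N^{-\alpha}$.

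The other jumps give a finite sum of terms $g(\xi(y))$ multiplied by bounded continuous functions. We have $g(\xi)\le j+\kappa\zeta$. Here $j$ is bounded in $L^2(\bb M_n)$ by \eqref{apriori}, and $\zeta\to0$ in $L^1(\bb M_n)$. These terms are therefore uniformly integrable, and $\int L^{zr}f\,dm=0$.

Lemma \ref{class} now applies to the normalized $\xi$-marginal of $m$. Let $\rho(\xi)$ be the spatial density of $\xi$. The spatial averages of $f$ converge $m$-a.e.\ to $\nu_\rho[f]$. By shift invariance, $\int\Theta f\,dm=\int\Theta\,\nu_\rho[f]\,dm$ for every bounded $\Theta=\Theta(t,v,\rho)$.
\end{proof}

\section{The commutator lemma}
\label{s5}

In this section we prove Lemma \ref{comm}. Define the bilinear expression
\[
\mc B(a,f)=af+f\mc L_na+\Gamma(a,f)=af+\sum_yq(\cdot,y)\big(a(y)-a(\cdot)\big)f(y).
\]
Since $we=\theta(U-\mc L_nU)$, we have $Y=\mc B(\theta,U)$. By Lemma \ref{elem} and Cauchy--Schwarz,
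\[
|Y|\le C\theta\big(|U|+\Gamma(U,U)^{1/2}\big).
\]
This gives the first inequality.

Write $f^z=f(\cdot+z/n)$. As $\mc B$ commutes with translations,
\begin{equation}\label{split}
n^{-\alpha}\mc L_nY=\sum_zp(z)\mc B(\theta^z-\theta,U^z)+n^{-\alpha}\mc B(\theta,\mc L_nU).
\end{equation}
The first form of $\mc B$, together with $\mc E_n(a,a)\le\|a\|_2\|\mc L_na\|_2$, shows that
\[
\|\mc B(a,U^z)\|_1\le2\big(\|a\|_2+\|\mc L_na\|_2\big)Q(e)^{1/2}.
\]
Take $a=\theta^z-\theta$. If $|z|\le n$, then $a$ and its first two derivatives are bounded by $C|z|\theta/n$. By Lemma \ref{elem}, $\|a\|_2+\|\mc L_na\|_2\le C\min\{1,|z|/n\}$ for all $z$. Since $\sum_zp(z)\min\{1,|z|/n\}\to0$, the first term of \eqref{split} satisfies the required bound.

For the second term, Cauchy--Schwarz gives $\sum_xq(x,y)|\theta(y)-\theta(x)|\le Cn^{\alpha/2}\theta(y)$. The second form of $\mc B$ then yields $\|\mc B(\theta,f)\|_1\le Cn^{\alpha/2}\<\theta,|f|\>$. With $f=\mc L_nU=U-\theta e$ we obtain
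\[
n^{-\alpha}\|\mc B(\theta,\mc L_nU)\|_1\le Cn^{-\alpha/2}\big(Q(e)^{1/2}+\<w,|e|\>\big).
\]
This completes the proof. \qed

\section{The marking lemma}
\label{s6}

In this section we prove Lemma \ref{mark}. We discard the particles that sit where a Green potential is large. This is a discrete version of the classical way of approximating a measure that charges no polar set by measures of finite energy; compare \cite{BGO}.

Fix $R\ge1$, $\epsilon\in(0,1)$ and $\lambda\ge1$. Let $\xi^R=\one_{B_R}\xi_0$ and $N_R=1+\sup_n\|\xi^R\|_1$. Define
\[
V=(\lambda-\mc L_n)^{-1}\xi^R,\qquad f=\min\{V/\epsilon,1\},\qquad \eta=\xi^R\one\{V\le\epsilon\}.
\]
Then $\|f\|_1\le N_R/(\lambda\epsilon)$, and
\[
\mc E_n(f,f)\le\epsilon^{-1}\mc E_n(f,V)\le\epsilon^{-1}\<f,\xi^R\>\le N_R/\epsilon .
\]
Using $(\epsilon/N_R)^{1/2}f$ in the definition of $\omega_n$, we get
\[
a_n:=\<w,\xi^R-\eta\>\le(N_R/\epsilon)^{1/2}\,\omega_n\big(\xi_0,N_R/(\lambda\epsilon)\big).
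\]
By {\bf (D)}, $\limsup_na_n\to0$ as $\lambda\to\infty$.

Put $e=\eta-\one_{B_R}v_0$. By Parseval's identity,
\[
Q(e)=(2\pi)^{-d}\int_{[-\pi n,\pi n]^d}\frac{|\widehat{\theta e}(k)|^2}{1+\sigma_n(k)}\,dk .
\]
The resolvent has a non-negative kernel, and $\theta\eta\le\eta\le\xi^R$. The set $\{\sigma_n\ge\lambda\}$ therefore contributes at most
\[
2\<\theta e,(\lambda-\mc L_n)^{-1}\theta e\>\le4\<\eta,V\>+4\lambda^{-1}\<w,v_0^2\>\le4\epsilon N_R+C/\lambda .
\]

By Lemma \ref{elem}, the set $\{\sigma_n<\lambda\}$ lies in a ball that does not depend on $n$. The empirical measure of $\xi^R$ converges weakly to $\one_{B_R}u_0\,dx$. Hence every limit point of the empirical measure of $\eta$ has a density $\bar u$ with $0\le\bar u\le\one_{B_R}u_0$. Along the corresponding subsequence, $\widehat{\theta e}$ converges boundedly. By Plancherel's theorem, the upper limit of the contribution of $\{\sigma_n<\lambda\}$ is at most
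\[
\int w(\one_{B_R}u_0-\bar u)^2dx\le M\int w(\one_{B_R}u_0-\bar u)\,dx\le M\limsup_na_n .
\]

Finally, $Q(\one_{B_R^c}v_0)\le M^2\<w,\one_{B_R^c}\>$ and $\<w,\xi_0-\eta\>=a_n+\<w\one_{B_R^c},\xi_0\>$. Thus $Q(\eta-v_0)+\<w,\xi_0-\eta\>$ vanishes when we let $n\to\infty$, $\lambda\to\infty$, $\epsilon\to0$ and $R\to\infty$, in this order. A diagonal choice of the parameters proves the lemma. \qed

\section{Existence and uniqueness for the hydrodynamic equation}
\label{s7}

In this section we prove Proposition \ref{wp}. For the fractional Laplacian it is known \cite{GMP}; see also \cite{BC,DEJ}. We give a short proof that covers all the operators allowed by {\bf (P)}.

\subsection{Existence}
Extend $\phi$ by zero to negative arguments. The equation $\partial_tu^n=\mc L_n\phi(u^n)$, $u^n_0=u_0$, is a globally Lipschitz differential equation in $L^\infty(\bb R^d)$. Since $\phi$ is monotone, two solutions with different data satisfy $\partial_t(u^n-\tilde u^n)_+\le\mc L_n(\phi(u^n)-\phi(\tilde u^n))_+$. Integrating against $w$ gives
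\[
\int w\,(u^n_t-\tilde u^n_t)_+\,dx\le e^{Ct}\int w\,(u_0-\tilde u_0)_+\,dx .
\]
Comparison with constants shows that $0\le u^n\le M$. Comparison with translates shows that $\{u^n_t\}_n$ is relatively compact in $L^1(w\,dx)$. For $F\in\mc C_c^\infty(\bb R^d)$, the maps $t\mapsto\int Fu^n_t$ are uniformly Lipschitz. Hence a subsequence converges in $L^1(w\,dx)$ for every $t$. By Lemma \ref{elem}\,ii), the limit is a weak solution.

\subsection{Uniqueness}
Let $u,u'$ be weak solutions. Mollify them as in Section \ref{s3.3}, with the same $\epsilon_n$, and put $e=v-v'$. Then $e_0=0$. By \eqref{parts} and Lemma \ref{comm},
\[
\frac d{dt}Q(e)\le-2\<w,e(\psi-\psi')\>+\kappa^{-1}\<w,(\psi-\psi')^2\>+CQ(e)+o(1).
\]
By \eqref{lip} and \eqref{moll}, the positive part of the sum of the first two terms tends to zero boundedly. Gronwall's lemma gives $Q(e_t)\to0$, and \eqref{dual} then gives $u_t=u'_t$ a.e. \qed

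\section{Arbitrary initial distributions}
\label{s8}

In this section we prove Theorem \ref{t3}\,i). Arbitrary initial laws were studied for interacting diffusions by Uchiyama \cite{Uch}. We show that {\bf (D)} becomes true after a vanishing time. The tool is that the difference of two marked particles is a time-changed random walk.

By Section \ref{s3.2}, we may assume that the initial configurations are deterministic. Decreasing $\gamma$ if necessary, we may also assume $\gamma<1$. Choose $\beta$ with
\[
\max\{1,d/\alpha\}<\beta<1/(1-\gamma).
\]
Mark the particles of $\xi^R=\one_{B_R}\xi_0$. For the $i$-th marked particle, let $X_i$ be its position and put
\[
b_i=b(\xi(X_i)),\qquad A_i(t)=\int_0^tb_i(t')\,dt',\qquad N_i=\eta(X_i)-1 .
\]
Fix $t\in(0,1]$ and write $[\![f]\!]=n^{-d}\sum_i\bb E\int_0^tf_i(t')\,dt'$.

\begin{lemma}\label{pair}
For $0<s<2\kappa t$,
\[
[\![bN\one\{A>s\}]\!]\le\int_s^{2\kappa t}\<\xi^R,P_r\xi^R\>\,dr .
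\]
The right side is at most $C_Rs^{1-\beta}$, and its upper limit as $n\to\infty$ is at most $C_Rt$. Here $C_R$ does not depend on $s$ or $t$.
\end{lemma}

\begin{proof}
For $0\le a\le2\kappa t$ let $\Psi(a,y)=\int_{a\vee s}^{2\kappa t}P_{r-a}(y)\,dr$. Then $\Psi\ge0$ and
\[
(\partial_a+\mc L_n)\Psi=-\one\{a>s,\ y=0\}.
\]
Let $i\ne i'$. Since $p$ is symmetric, the drift of $\Psi(A_i+A_{i'},X_i-X_{i'})$ is $(b_i+b_{i'})(\partial_a+\mc L_n)\Psi$. Hence
\[
\bb E\int_0^tb_i\one\{A_i>s,\ X_i=X_{i'}\}\,dt'\le\Psi\big(0,X_i(0)-X_{i'}(0)\big).
\]
Summing over the pairs proves the inequality. The first bound on its right side follows from \eqref{heat}. For the second, note that for $r\ge s$,
\[
\<\xi^R,P_r\xi^R\>\le(2\pi)^{-d}\int_{\bb R^d}|\widehat{\xi^R}(k)|^2e^{-cs|k|^\alpha}dk .
\]
By dominated convergence, this has a limit that is at most $\int_{B_R}u_0^2$.
\end{proof}

Fix $K\ge1$. Call particle $i$ \emph{crowded} if $N_i\ge K$ and $\eta(X_i)\ge\xi(X_i)/2$, and let $I_i$ be the indicator of this event. For a crowded particle, $\xi(X_i)\le4N_i$, so $b_i\ge cN_i^{\gamma-1}$. Therefore
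\[
I\le CbN^{1-\gamma}\qquad\text{and}\qquad I\le CK^{-\gamma}bN .
\]
Since $dA_i=b_i\,dt$, we have $[\![b\one\{s<A\le2s\}]\!]\le C_Rs$. H\"older's inequality and Lemma \ref{pair} give
\[
[\![I\one\{s<A\le2s\}]\!]\le C_Rs^\gamma s^{(1-\beta)(1-\gamma)}=C_Rs^{1-\beta(1-\gamma)} .
\]
The exponent is positive, and $A_i>0$ at positive times. Summing over dyadic scales, we see that $[\![I\one\{A\le s\}]\!]\to0$ as $s\to0$, uniformly in $n$. By Lemma \ref{pair} again, $\limsup_n[\![I\one\{A>s\}]\!]\le C_RK^{-\gamma}t$. Hence
\[
\limsup_n\,[\![I]\!]\le C_RK^{-\gamma}t .
\]

At a site with $\xi\ge2K+2$, either $\xi\le2\zeta$, or $\xi\le2\eta$ and all marked particles there are crowded. Using \eqref{mass}, we conclude that
\begin{equation}\label{layer}
\limsup_n\frac1t\int_0^t\bb E\<w,\xi_s\one\{\xi_s\ge2K+2\}\>ds\le\epsilon(K),
\end{equation}
where
\[
\epsilon(K)=\inf_R\Big\{C_RK^{-\gamma}+C\limsup_n\<w\one_{B_R^c},\xi_0\>\Big\}.
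\]
This bound does not depend on $t$, and it tends to $0$ as $K\to\infty$ by {\bf (T)}.

Choose $t_n\to0$ so slowly that \eqref{layer} holds with $t=t_n$ for all $K\in\bb N$. Let $t_n^*$ be uniform on $[0,t_n]$ and independent of the process. The laws of $\xi_{t^*_n}$ are associated to $u_0$ by \eqref{equi}. They satisfy {\bf (T)} by \eqref{tail}, and {\bf (D)} by \eqref{UI} and \eqref{layer}. Condition {\bf (G)} holds because $g(k)\to\infty$. Theorem \ref{t1} thus applies to $(\xi_{t_n^*+t})_{t\ge0}$. The time shift can be removed from \eqref{HL} by \eqref{equi}, and from \eqref{LE} because $f$ is bounded. \qed

\appendix

\section{Necessity of condition {\bf (D)}}
\label{A}

Here we prove Theorem \ref{t2}. Suppose that {\bf (D)} fails. Then there are $\epsilon>0$ and $\delta_n\to0$ such that $\nu^n(\omega_n(\xi,\delta_n)>\epsilon)\ge\epsilon$ along a subsequence. Use the coupling of Section \ref{s3.2} for association, for {\bf (T)}, and for the conditional probabilities, given $\xi_0$, of an error larger than $1/l$ in \eqref{HL} or \eqref{LE}. Here $l\in\bb N$, $T$ is rational, $F$ runs over a countable dense set, and $f=\xi(0)\wedge A$ with $A\in\bb N$. With positive probability, $\omega_n(\xi_0,\delta_n)>\epsilon$ infinitely often. We thus obtain a deterministic subsequence along which all these statements hold and $\omega_n(\xi_0,\delta_n)>\epsilon$.

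Choose admissible functions $f_n$ with $\<wf_n,\xi_0\>>\epsilon$. If $a$ is small and $R$ is large, the sets $\mc A_n=\{f_n\ge a\}\cap B_R$ satisfy $\<\one_{\mc A_n},\xi_0\>\ge\epsilon/2$ for large $n$. Let $W_n(x)$ be the probability that the walk generated by $\mc L_n$, started at $x$ and killed at rate $\delta_n^{-1}$, hits $\mc A_n$. This function minimizes $\delta_n^{-1}\|W\|_2^2+\mc E_n(W,W)$ among all $W$ with $W\ge1$ on $\mc A_n$. Comparison with $f_n/a$ shows that the minimum is at most $2/a^2$.

The function $(\delta_n^{-1}-\mc L_n)W_n$ is non-negative and is supported on $\mc A_n$, where $W_n=1$. Its total mass equals both that minimum and $\delta_n^{-1}\|W_n\|_1$. Therefore
\[
\|W_n\|_1\le2\delta_n/a^2,\qquad\|\mc L_nW_n\|_1\le4/a^2,\qquad\mc E_n(W_n,W_n)\le2/a^2 .
\]
For large $n$ we have $(\delta_n^{-1}-\mc L_n)w\ge0$, so $W_n\le C_Rw$ by the maximum principle.

Apply \eqref{mart} to $W_n$. Since $g$ is bounded, the drift is bounded and the martingale tends to zero. For a small rational $T>0$, with probability tending to one, $\<W_n,\xi_t\>\ge\epsilon/4$ for all $t\le T$. On this event,
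\[
\frac{\epsilon T}4\le AT\|W_n\|_1+C_R\int_0^T\<w,\xi_t-\xi_t\wedge A\>\,dt .
\]
By \eqref{HL}, \eqref{LE}, \eqref{tail} and $u\le\rho_c$, the right side converges in probability to
\[
C_R\int_0^T\!\!\int w\,\big(u_t-\nu_{u_t}[\xi(0)\wedge A]\big)\,dx\,dt .
\]
This tends to $0$ as $A\to\infty$, a contradiction. \qed

\section{Frozen profiles}
\label{B}

Here we prove Theorem \ref{t3}\,ii). The mechanism is the one found by Brezis and Friedman \cite{BF} for very fast diffusion: point masses do not spread.

Let $a=d/\alpha>1$. Take $F\in\mc C_c^\infty(B_1)$ with $0\le F\le1$ and $F(0)=1$. The functions $\mc L[F(\cdot/r)]=r^{-\alpha}(\mc LF)(\cdot/r)$ are bounded in $L^a$ and tend weakly to $0$ as $r\to0$. By Mazur's lemma, for each $\epsilon>0$ there is a convex combination $F^\epsilon$ of the functions $F(\cdot/r)$, $r<\epsilon$, with $\|\mc LF^\epsilon\|_{L^a}\le\epsilon$.

Let $\pi=\sum_i\pi_i\delta_{y_i}$ be a finite sum of atoms. Put $\lfloor\pi_in^d\rfloor$ particles at a site nearest to $y_i$, and let $F_i=F^\epsilon(\cdot-y_i)$. By H\"older's inequality and Lemma \ref{elem},
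\[
|\<\mc L_nF_i,g(\xi_t)\>|\le C\|\mc L_nF_i\|_a\|\xi_0\|_1^{1-\alpha/d}\le C\epsilon+o(1).
\]
The martingale in \eqref{mart} tends to zero. So, with probability tending to one, the ball of radius $\epsilon$ around $y_i$ carries mass at least $\pi_i-C(T)\epsilon$ at all times $t\le T$. The total mass is conserved and $\epsilon$ is arbitrary. Hence the empirical measure converges to $\pi$ in probability, uniformly on $[0,T]$.

Approximate $u_0\,dx$ weakly by such measures $\pi$, supported in a fixed ball. A diagonal argument gives the required configurations. The constant trajectory $u_0$ solves \eqref{pde} only if $\mc L\phi(u_0)=0$. Taking Fourier transforms, we see that this forces $u_0=0$ a.e. \qed

\begin{remark}\label{rem}
The same construction shows that {\bf (H)} cannot replace {\bf (D)} for bounded rates. Take $g(k)=\one\{k>0\}$ and $\alpha<d$, and add the piles to a sample of $\nu_\rho$. The marginals of $\nu_\rho$ are geometric, so each added particle costs entropy $\log(1/\phi(\rho))$, and {\bf (H)} holds. In the basic coupling the background stays in equilibrium. The added particles leave a site that they occupy with total interaction rate at most $1$, so the proof above applies to them. The profile $\rho+u_0$ therefore does not move.
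\end{remark}

\end{document}
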